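\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Pos}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Exotic diffeomorphisms in positive curvature]{Exotic diffeomorphisms and connected sums in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

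\begin{document}

\begin{abstract}
We prove that the pullback of the round metric by any diffeomorphism of $S^6$ or $S^7$ can be deformed to the round metric through metrics with positive sectional curvature, and that on $S^9$ the only obstruction is the $\alpha$-invariant. We also show that the homotopy spheres carrying a positively curved metric with a totally geodesic hypersurface form a group. Connected sums of its elements with real, complex and quaternionic projective spaces, and with all homotopy spheres obtained by quaternionic gluing, admit positive curvature.
\end{abstract}

\maketitle

\section{Introduction}

An orientation-preserving diffeomorphism $f$ of $S^n$ determines a homotopy sphere $\Sigma_f=D^{n+1}\cup_f D^{n+1}$, and also a metric $f^*h$ isometric to the round metric $h$. Given a curvature condition satisfied by $h$, a basic problem is to decide for which $f$ there is a path from $h$ to $f^*h$ along which the condition holds. Under strict $\tfrac14$-pinching, such a path forces $f$ to be isotopic to the identity, by work of Farrell, Gang, Knopf and Ontaneda~\cite{fgko}. For positive scalar curvature, Hitchin~\cite{hitchin} proved that the spin index $\alpha(\Sigma_f)$ must vanish, and Frenck~\cite{frenck} reduced the problem to spin bordism in high dimensions. Positive sectional curvature ($\sec>0$) lies between these conditions. As far as we know, it has been open whether such a path exists for even one $f$ with $\Sigma_f$ exotic.

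Exotic spheres with $\sec>0$ were found very recently. He, Liu and Yau~\cite{hly} treated all homotopy $7$-spheres, and their construction was extended to other dimensions by Galaz-Garc\'ia~\cite{gg1,gg2}, Chen, Deng, Ni and Zhang~\cite{cdnz}, and Liu, Liu and Yau~\cite{lly}. The quaternionic gluing in \cite{hly,lly} joins two disks for which only the \emph{sum} of the second fundamental forms is required to be positive, so it does not provide a path of positively curved metrics on $S^n$. It also depends on a representation of the group $S^3$ of unit quaternions, and the connected sums in \cite[Thm.~A]{lly} are formed with this representation fixed. In this paper, we construct the paths, and use them to form connected sums of spheres that come from unrelated representations.

To state the results, let $S^3$ act orthogonally on $\R^{n+1}$, and let $a,b\colon S^n\to S^3$ be smooth maps with
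\begin{equation}\label{eq:ab}
a(q\cdot x)=q\,a(x)\,q^{-1},\qquad b(q\cdot x)=b(x).
\end{equation}
Then $f(x)=\big(b(x)a(x)^{-1}\big)\cdot x$ is an orientation-preserving diffeomorphism of $S^n$, which we call a \emph{quaternionic twist}. These are precisely the gluing maps of \cite[Thm.~A]{lly}.

\begin{mainthm}\label{thm:A}
Let $f$ be a quaternionic twist of $S^n$, $n\geq5$, for a representation with a nonzero fixed vector. Then $h$ and $f^*h$ are joined by a path of metrics with $\sec>0$. Such a path exists for every diffeomorphism of $S^6$ and of $S^7$. It exists for an orientation-preserving diffeomorphism $f$ of $S^9$ if and only if $\alpha(\Sigma_f)=0$.
\end{mainthm}

The two curvature estimates behind this result are those of \cite{hly}, in the operator form given in \cite{lly}. The first relies on Thorpe's method~\cite{thorpe} of modifying the curvature operator with a $4$-form. Our contribution is to apply them one dimension lower, to a segment of connections on the \emph{trivial} bundle over $S^n$ whose endpoints are gauge equivalent, and then to deform the resulting metrics to the round one.

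Denote by $\Theta_{n+1}$ the group of oriented homotopy $(n+1)$-spheres. Let $\Theta^+_{n+1}$ be the set of classes $\Sigma_f$ for which $h$ and $f^*h$ are joined by a path with $\sec>0$. This set has an intrinsic description.

\begin{mainthm}\label{thm:B}
For $n\geq5$, the set $\Theta^+_{n+1}$ is a subgroup of $\Theta_{n+1}$. It consists exactly of the homotopy spheres that admit a metric with $\sec>0$ and a closed embedded totally geodesic hypersurface.
\end{mainthm}

In particular, all homotopy spheres of dimensions $7$ and $8$ admit such metrics. Elements of $\Theta^+_{n+1}$ can also be added to other positively curved manifolds.

\begin{mainthm}\label{thm:C}
Let $M^{n+1}$, $n\geq5$, be a real, complex or quaternionic projective space, or the sphere $\Sigma_f$ of a quaternionic twist $f$ for an arbitrary representation. Then $M\#\Sigma$ admits $\sec>0$ for every $\Sigma\in\Theta^+_{n+1}$. In particular, if $f_0,\dots,f_k$ are quaternionic twists of $S^n$, for possibly different representations of which at most one lacks a nonzero fixed vector, then $\Sigma_{f_0}\#\cdots\#\Sigma_{f_k}$ admits $\sec>0$.
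\end{mainthm}

Thus the problem in the first paragraph is completely solved for $\sec>0$ when $n=6,7,9$. We do not determine $\Theta^+_{n+1}$ in general.

The paper is arranged as follows. Section~\ref{sec:basics} collects curvature formulas and elementary facts about $\Theta^+_{n+1}$. In Section~\ref{sec:twists}, we construct the paths of metrics. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:sums}. Section~\ref{sec:examples} completes the proof of Theorem~\ref{thm:A} and gives examples. An application to Ricci flow and two questions are in Section~\ref{sec:open}.

\section{Definitions and Basic Properties}\label{sec:basics}

We write $h$ for the unit round metric on a sphere of any dimension, and set $x_\pm=\max\{\pm x,0\}$. Curvature operators are normalized so that the one of $h$ is the identity.

\subsection{Modified curvature operators}
A $4$-form $\omega$ defines a quadratic form $\beta\mapsto\omega(\beta\wedge\beta)$ on bivectors, which vanishes on decomposable ones. Hence, if $R+\omega$ is positive-definite for some $\omega$, then $\sec>0$, see \cite{thorpe}. A metric with this property at every point is said to have \emph{strongly positive curvature}.

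Bettiol and Mendes~\cite[proof of Thm.~A]{bm} showed that, for a Riemannian submersion with horizontal space $\mathcal H$ and O'Neill tensor $A$, the curvature operator of the base differs from $\overline R|_{\Lambda^2\mathcal H}+3A^*A$ by a $4$-form. Here $\overline R$ is the curvature operator of the total space. This gives the following.

\begin{lemma}\label{lem:submersion}
If $\overline R+\overline\omega$ is positive-definite on $\Lambda^2\mathcal H$ at a point, for some $4$-form $\overline\omega$, then the base has strongly positive curvature at the image of that point.
\end{lemma}

\subsection{Warped products}
Consider the metric $\dd t^2+F(t)^2h+r(t)^2h$ on the product of an interval and two spheres, whose tangent spaces we denote by $\mathcal A$ and $\mathcal V$. Its curvature operator acts on the summands $\partial_t\wedge\mathcal A$, $\Lambda^2\mathcal A$, $\partial_t\wedge\mathcal V$, $\mathcal A\otimes\mathcal V$ and $\Lambda^2\mathcal V$ by the respective scalars
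\begin{equation}\label{eq:eigen}
K_1=-\frac{F''}{F},\qquad K_2=\frac{1-F'^2}{F^2},\qquad -\frac{r''}{r},\qquad -\frac{F'r'}{Fr},\qquad \frac{1-r'^2}{r^2}.
\end{equation}

Suppose that $S^3$ acts isometrically on $(B,g)$, and that $r>0$ is an invariant function. The map $(x,u)\mapsto u^{-1}\cdot x$ identifies $B$ with the quotient of $(B\times S^3,g+r^2h)$ by the free action $q\cdot(x,u)=(q\cdot x,qu)$. Pulling back covectors shows that the dual of the quotient metric is
\begin{equation}\label{eq:dual}
g^{-1}+r^{-2}\sum_i v_i^*\otimes v_i^*,
\end{equation}
where $v_i^*$ are the action fields on $B$ of an orthonormal basis of the Lie algebra. The same formula holds for circle actions. For constant $r$, this is a Cheeger deformation~\cite{cheeger} of $g$.

\subsection{The paraboloid}
Let $P$ be the solution of $P'=(1+P^2)^{-1/2}$ with $P(0)=0$. Then $\mathfrak p=\dd t^2+P^2h$ is the metric of a paraboloid of revolution. It is smooth on Euclidean space, and
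\begin{equation}\label{eq:parab}
K_1=(1+P^2)^{-2},\qquad K_2=(1+P^2)^{-1}.
\end{equation}
Denote by $B_T$ its closed ball of radius $T$ about the origin.

\begin{definition}\label{def:tip}
A closed manifold has a \emph{parabolic tip} if, for every $T>0$, it admits a metric with $\sec>0$ that contains an isometric copy of $B_T$ of codimension zero.
\end{definition}

It suffices to find, for each $T$, metrics with $\sec>0$ that are arbitrarily $C^2$-close to $\mathfrak p$ on an embedded copy of $B_{T+1}$. Indeed, $\mathfrak p$ has $\sec>0$, so interpolating with a fixed cutoff function on $B_{T+1}\setminus B_T$ then preserves $\sec>0$.

\subsection{The subgroup}\label{subsec:group}
Let $\Pos$ be the space of metrics with $\sec>0$ on $S^n$, with the smooth topology, and let $\Pos_0$ be the path component of $h$. Since $\Pos$ is open, paths in it can be taken smooth and constant near their endpoints. Diffeomorphisms permute the path components of $\Pos$, and $f^*h\in\Pos_0$ if and only if $f^*\Pos_0=\Pos_0$. Such $f$ therefore form a subgroup of $\Diff^+(S^n)$ containing the identity component. For $n\geq5$, the map $f\mapsto\Sigma_f$ induces an isomorphism $\pi_0\Diff^+(S^n)\cong\Theta_{n+1}$, by the theorems of Smale and Cerf~\cite{cerf}. Hence $\Theta^+_{n+1}$ is a subgroup, and $\Sigma_f\in\Theta^+_{n+1}$ if and only if $f^*h\in\Pos_0$.

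\section{Quaternionic Twists}\label{sec:twists}

In this section, we prove the first statement of Theorem~\ref{thm:A}. Lemmas~\ref{lem:cap} and~\ref{lem:outside} are versions of \cite[Props.~2.1 and~3.2]{lly}, which build on \cite{hly}; the $4$-form cancellation also appears in \cite{cdnz}. We give proofs because we need a single smooth profile, with control of the parameters near one pole.

\subsection{Setup}\label{subsec:setup}
Let $V$ be an orthogonal representation of $S^3$ of dimension $m\geq5$. On the unit sphere $S^m\subset\R\oplus V$, let $t$ be the distance to the south pole, and let $D=\{t\leq1\}$. Consider the following data:
\begin{itemize}
\item[(i)] a Euclidean vector bundle $E\to S^m$ of rank $4$, with a lift of the action by isometric automorphisms that is free on the unit sphere bundle $SE$;
\item[(ii)] an equivariant isometric trivialization of $E$ over $\{t>3/4\}$, with fiber $\Hq$, on which $S^3$ acts by left multiplication;
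\item[(iii)] a smooth family $\nabla^\tau$, $\tau\in[0,1]$, of invariant metric connections, all equal to the product connection over $\{t>3/4\}$.
\end{itemize}
Given an invariant metric $g$ and an invariant function $r>0$ on $S^m$, let $G_\tau$ be the connection metric of $\nabla^\tau$ on $SE$, with base $g$ and round fibers of radius $r$. It descends to a metric $g_\tau$ on $SE/S^3$.

\subsection{The cap}
Over $D$, sufficient concavity of $r$ compensates for the curvature of all the connections at once.

\begin{lemma}\label{lem:cap}
There are $\Lambda,r_0>0$, depending only on the connections $\nabla^\tau$ over $D$, with the following property. If
\[
g=h,\qquad r\leq r_0,\qquad |\dd\log r|\leq1,\qquad -\Hess r\geq\tfrac12\Lambda r^3\,h
\]
hold on $D$, then every $G_\tau$ has strongly positive curvature over $D$.
\end{lemma}

\begin{proof}
Let $H$ and $\mathcal V$ be the horizontal and vertical spaces of $SE\to S^m$, and let $\Omega$ be the curvature of $\nabla^\tau$. Assume $r\leq1$. The fibers are umbilic, with mean curvature vector $-\nabla\log r$, and the O'Neill tensor has norm $O(r)$. The Gray--O'Neill formulas \cite[Thm.~9.28]{besse}, which are written out for these metrics in \cite[(2.3)--(2.8)]{lly}, give the curvature operator in blocks:
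\begin{equation}\label{eq:blocks}
\bordermatrix{ & \Lambda^2H & H\otimes\mathcal V & \Lambda^2\mathcal V\cr
\Lambda^2H & \id+O(r^2) & O(r) & O(1)\cr
H\otimes\mathcal V & O(r) & -r^{-1}\Hess r\otimes\id+N+O(r^2) & O(r)\cr
\Lambda^2\mathcal V & O(1) & O(r) & r^{-2}\id+O(1)}.
\end{equation}
The implicit constants depend only on bounds for $\Omega$ and its covariant derivative. The remaining term is
\[
\langle N(X\wedge U),Y\wedge W\rangle=\pm\tfrac12\, r^2\big\langle\Omega(X,Y)U,W\big\rangle_E,
\]
where the sign depends on the convention for $\Omega$.

The right side is skew-symmetric in $X,Y$ and also in $U,W$. Thus $N$ is the middle block of a $4$-form $-\omega\in\Lambda^2H\otimes\Lambda^2\mathcal V$ of norm $O(1)$. Adding $\omega$ to \eqref{eq:blocks} removes $N$, and otherwise changes only the two off-diagonal corner blocks, which remain $O(1)$.

Let $\beta$ be a bivector whose three components have norms $x$, $y/r$ and $rz$. For a constant $c$ independent of $\tau$, $r$ and $\Lambda$, we obtain
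\[
\langle(R+\omega)\beta,\beta\rangle\geq x^2+\big(\tfrac12\Lambda-c\big)y^2+z^2-c\,xy-c\,r\,(x^2+y^2+z^2).
\]
Take $\Lambda=c^2+2c+2$. Since $c\,xy\leq\frac12x^2+\frac12c^2y^2$, the right side is at least $(\frac12-cr)(x^2+y^2+z^2)$. This is positive for $\beta\neq0$ if $r_0$ is small.
\end{proof}

\subsection{The profile}
Fix $\Lambda$ as above, and let $0<\delta<1/10$. The function $P_\delta(s)=\delta P(s/\delta)$ satisfies $P_\delta'=\delta(\delta^2+P_\delta^2)^{-1/2}$. Define $\ell$ by $P_\delta(\ell-\frac32)=\sin\frac32$, so that $2<\ell<3+1/\delta$. The function equal to $\sin t$ on $[0,\frac32]$ and to $P_\delta(\ell-t)$ on $[\frac32,\ell]$ has a concave corner at $\frac32$. Round this corner inside $[1.4,1.6]$, keeping the second derivative negative, and call the result $F$.

Then $g_F=\dd t^2+F^2h$ is a smooth metric on a sphere. We identify this sphere equivariantly with $S^m$ by a reparametrization of the polar angle that is the identity on $[0,1]$ and affine near the north pole. In particular, $g_F=h$ on $D$. We claim that
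\begin{equation}\label{eq:F}
\begin{gathered}
K_1>0,\qquad K_2\geq\tfrac12,\qquad F\,(F')_-\leq2\delta\qquad\text{on }[0,\ell],\\
F\leq\delta,\qquad K_1\geq\tfrac14\delta^{-2}\qquad\text{on }[\ell-\delta,\ell].
\end{gathered}
\end{equation}
Outside $[1.4,1.6]$, this follows from the explicit formulas. On that interval, concavity and the values at the endpoints give $0.89\leq F\leq1.03$ and $-\delta/0.89\leq F'\leq0.17$, which imply the claim there as well.

Next, fix a smooth nondecreasing $\chi\colon[0,\infty)\to[0,1]$ with $\chi(t)=\sin t$ on $[0,1]$ and $\chi=1$ on $[\frac32,\infty)$. Define $\psi$ on $[0,\ell]$ by
\[
\psi(0)=0,\qquad \psi'(t)=\Lambda\,\chi(t)\,\chi\big(2(\ell-t)/\delta\big).
\]
This is a smooth function on $S^m$ with $0\leq\psi'\leq\Lambda$. We have $\psi''\geq0$ on $[0,\ell-\delta]$, and $|\psi''|=O(1/\delta)$ on $[\ell-\delta,\ell]$. For $\theta\in[0,1]$, set
\begin{equation}\label{eq:r}
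\varepsilon=\delta^{2/3},\qquad r_\theta=\varepsilon-\theta\,\varepsilon^3\psi.
\end{equation}
Since $0\leq\varepsilon^2\psi\leq\varepsilon^2\Lambda\ell=O(\delta^{1/3})$, for small $\delta$ we have
\begin{equation}\label{eq:rbounds}
\tfrac12\varepsilon^3\leq r_\theta^3\leq\varepsilon^3,\qquad |r_\theta'|\leq r_\theta<1.
\end{equation}

\begin{lemma}\label{lem:outside}
For all small $\delta$ and all $\theta\in[0,1]$, the quotient of $(S^m\times S^3,\,g_F+r_\theta^2h)$ by $S^3$ has strongly positive curvature.
\end{lemma}

\begin{proof}
Write $r=r_\theta$. There is a constant $L$, depending only on $V$, such that the action fields on $(S^m,g_F)$ satisfy $|v^*|\leq LF|v|$. They are orthogonal to $\partial_t$, and the action fields on the second factor have length $r|v|$. Therefore, the orthogonal complement $\mathcal H$ of an orbit is the graph of a linear map $J\colon TS^m\to\mathcal V$ with
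\[
J\partial_t=0,\qquad \|J\|\leq LF/r.
\]

Away from the poles, an element $\beta\in\Lambda^2\mathcal H$ is the lift of some $\partial_t\wedge Z+\zeta$, with $Z\in\mathcal A$ and $\zeta\in\Lambda^2\mathcal A$. Its component in $\partial_t\wedge\mathcal V$ is $\partial_t\wedge JZ$. Its component in $\mathcal A\otimes\mathcal V$ is, up to sign, the composition of $J$ with the skew-symmetric matrix of $\zeta$. It thus has squared norm at most $2\|J\|^2|\zeta|^2$. The component in $\Lambda^2\mathcal V$ contributes a nonnegative term, since $|r'|<1$. By \eqref{eq:eigen}, \eqref{eq:F} and \eqref{eq:rbounds},
\begin{align*}
\langle\overline R\beta,\beta\rangle
&\geq\Big(K_1-L^2F^2\,\frac{(r'')_+}{r^3}\Big)|Z|^2+\Big(K_2-2L^2F\,\frac{(F'r')_+}{r^3}\Big)|\zeta|^2\\
&\geq\big(K_1-2L^2F^2(\psi'')_-\big)|Z|^2+\big(\tfrac12-8L^2\Lambda\delta\big)|\zeta|^2.
\end{align*}
The first coefficient equals $K_1$ on $[0,\ell-\delta]$, and is at least $\frac14\delta^{-2}-O(\delta)$ on $[\ell-\delta,\ell]$. So, for each small $\delta$, both coefficients have a positive lower bound on $[0,\ell]$. By continuity, $\overline R$ is positive-definite on $\Lambda^2\mathcal H$ also over the poles. The conclusion follows from Lemma~\ref{lem:submersion}.
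\end{proof}

\begin{proposition}\label{prop:quotient}
In the setup of Subsection~\ref{subsec:setup}, take $g=g_F$ and $r=r_\theta$ with $\theta=1$. If $\delta$ is small, then $g_\tau$ has strongly positive curvature for all $\tau\in[0,1]$. Moreover, $SE/S^3$ has a parabolic tip.
\end{proposition}

\begin{proof}
On $D$, we have $\psi=\Lambda(1-\cos t)$, and hence
\[
-\Hess r=\varepsilon^3\Lambda\cos t\;h\geq\tfrac12\Lambda r^3\,h.
\]
Thus Lemmas~\ref{lem:cap} and~\ref{lem:submersion} apply over $D$ when $\delta$ is small. Over the complement of $D$, the connections are trivial and Lemma~\ref{lem:outside} applies.

For the last statement, fix $T$. For small $\delta$, the ball of radius $T+1$ about the north pole in the metric $\delta^{-2}g_F$ is $B_{T+1}$. By \eqref{eq:dual}, the dual of $\delta^{-2}g_\tau$ on this ball is $\mathfrak p^{-1}+(\delta/r)^2\sum_i v_i^*\otimes v_i^*$. There, $\psi-\psi(\ell)$ is $\delta$ times a fixed smooth function. It follows from \eqref{eq:r} that $(\delta/r)^2=O(\delta^{2/3})$ in $C^2(B_{T+1})$. The comment after Definition~\ref{def:tip} concludes the proof.
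\end{proof}

\subsection{The path}
Given maps $a,b$ satisfying \eqref{eq:ab} on the unit sphere $S$ of a representation, define
\begin{equation}\label{eq:gauge}
\gamma\colon S\times\Hq\longrightarrow S\times\Hq,\qquad \gamma(x,u)=\big(x,\,a(x)\,u\,b(x)^{-1}\big).
\end{equation}
This map is a rotation on each fiber, and it commutes with the action by \eqref{eq:ab}. It therefore induces an orientation-preserving diffeomorphism of $(S\times S^3)/S^3\cong S$. Evaluating at $u=1$ shows that this diffeomorphism is the quaternionic twist $f$.

\begin{theorem}\label{thm:path}
Let $f$ be a quaternionic twist of the unit sphere $S^n\subset\R\oplus V$, where $S^3$ acts trivially on $\R$ and $n\geq5$. Then $h$ and $f^*h$ are joined by a path of metrics with strongly positive curvature.
\end{theorem}

\begin{proof}
Write $g\sim g'$ if two metrics are joined by such a path. This relation is preserved by pullbacks.

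Moving points along meridians gives a smooth equivariant homotopy from the identity of $S^n$ to a map that sends $\{t\geq\frac12\}$ to the north pole. Precomposing $a$ and $b$ with it preserves \eqref{eq:ab}, and hence changes $f$ by an isotopy. So we may assume that $a$ and $b$ are constant on $\{t\geq\frac12\}$.

Let $E=S^n\times\Hq$, with product connection $\nabla^0$, and set
\[
\nabla^\tau=(1-\tau)\,\nabla^0+\tau\,\gamma^*\nabla^0.
\]
These metric connections are invariant, because $\gamma$ commutes with the action. They all equal $\nabla^0$ over $\{t>\frac12\}$, where $\gamma$ is a constant rotation. Fix $\delta$ so small that Lemma~\ref{lem:outside} and Proposition~\ref{prop:quotient} hold. The latter gives $g_0\sim g_1$ on $SE/S^3\cong S^n$. Since $\gamma$ covers the identity and is a fiberwise isometry, we have $G_1=\gamma^*G_0$, and hence $g_1=f^*g_0$.

We now show that $g_0\sim h$. By Lemma~\ref{lem:outside}, we may decrease $\theta$ from $1$ to $0$, which makes $r$ constant. For every constant $r>0$, the curvature operator of $g_F+r^2h$ is positive-definite on $\Lambda^2\mathcal H$. Indeed, $g_F$ has positive curvature operator, and $\mathcal H$ projects isomorphically onto $TS^n$. Decreasing $r^{-2}$ to $0$ in \eqref{eq:dual} thus gives $g_0\sim g_F$.

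After a rescaling and an isotopy of the polar angle, $g_F$ takes the form $\dd t^2+\widetilde F^2h$, where $t\in[0,\pi]$ is the usual polar angle. Every convex combination of $\widetilde F$ and $\sin t$ closes up smoothly at both poles and has $K_1>0$ on $[0,\pi]$. By concavity, it also has $K_2>0$. Hence $g_F\sim h$. Altogether,
\[
h\sim g_0\sim g_1=f^*g_0\sim f^*h.\qedhere
\]
\end{proof}

\section{Connected Sums and Totally Geodesic Hypersurfaces}\label{sec:sums}

We now convert paths in $\Pos$ into metrics in one dimension higher. For scalar curvature, this is the familiar passage from isotopy to concordance \cite{gl}. Here the radial planes must also be controlled. To do so, we traverse the path on a logarithmic scale, as in the Ricci-positive necks of Perelman~\cite{perelman}.

\subsection{The neck}

\begin{proposition}\label{prop:neck}
If $M^{n+1}$ has a parabolic tip and $\Sigma\in\Theta^+_{n+1}$, then $M\#\Sigma$ admits $\sec>0$. More precisely, there is $T$ such that any metric with $\sec>0$ on $M$ containing $B_T$ yields one on $M\#\Sigma$ that is unchanged outside $B_T$.
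\end{proposition}

\begin{proof}
Let $f^*h\in\Pos_0$. Choose a smooth family $k_\tau\in\Pos$, $\tau\in\R$, with $k_\tau=h$ for $\tau\leq0$ and $k_\tau=f^*h$ for $\tau\geq1$. Let $\kappa>0$ be a lower bound for the sectional curvatures of all $k_\tau$. For small $\eta>0$, consider on $\R^{n+1}$ the metric
\begin{equation}\label{eq:neck}
\dd t^2+P(t)^2\,k_{\tau(t)},\qquad \tau(t)=\eta\log P(t)-1.
\end{equation}
It is locally isometric to $\mathfrak p$ outside the region $e^{1/\eta}\leq P\leq e^{2/\eta}$, so we only need to estimate its curvature in this region. Set $\lambda=P'/P$. By \eqref{eq:parab},
\[
\tfrac12\lambda^2\leq-\frac{P''}{P}\leq\lambda^2,\qquad \lambda\leq\frac{e^{-1/\eta}}{P},\qquad \tau'=\eta\lambda,\qquad|\tau''|\leq2\eta\lambda^2.
\]

The shape operator of a level set of $t$ is $\mathcal S=\lambda\id+\frac12\tau'\,k_\tau^{-1}\partial_\tau k_\tau$. Let $X,Y$ be orthonormal vectors tangent to it. The Riccati, Codazzi and Gauss equations give, respectively,
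\begin{align*}
\sec(X\wedge\partial_t)&=-\big\langle(\partial_t\mathcal S+\mathcal S^2)X,X\big\rangle=-P''/P+O(\eta\lambda^2),\\
\big\langle R(X\wedge Y),X\wedge\partial_t\big\rangle&=O(\eta\lambda/P),\\
\sec(X\wedge Y)&\geq\kappa/P^2-O(\lambda^2),
\end{align*}
with constants depending only on the family $k_\tau$. Every tangent plane has the form $X\wedge(yY+z\partial_t)$ for such $X,Y$, with $y^2+z^2=1$. For small $\eta$, its curvature is at least
\[
\frac{\kappa}{2}\Big(\frac yP\Big)^2-O(\eta)\,\frac{|y|}{P}\,|z|\lambda+\frac14(z\lambda)^2>0.
\]

Fix such an $\eta$, and choose $T$ with $P(T)>e^{2/\eta}$. Near $t=T$, the map $\id\times f$ is an isometry from \eqref{eq:neck} to $\mathfrak p$. We may therefore remove $B_T$ from $M$ and glue in the ball $\{t\leq T\}$ with the metric \eqref{eq:neck}, using $f$. The result is $M\#(\pm\Sigma_f)$, with a sign that depends only on orientation conventions. Since $\Theta^+_{n+1}$ is a group, the claim follows.
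\end{proof}

\subsection{Manifolds with a parabolic tip}

\begin{lemma}\label{lem:tips}
The following manifolds of dimension $n+1\geq6$ have a parabolic tip:
\begin{itemize}
\item[(i)] $S^{n+1}$, with metrics that have a totally geodesic equator disjoint from $B_T$;
\item[(ii)] real, complex and quaternionic projective spaces;
\item[(iii)] $\Sigma_f$, for every quaternionic twist $f$ of $S^n$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\ell>1$, choose a smooth function $F$ on $[0,2\ell]$ that equals $P$ on $[0,\ell-1]$, is symmetric about $\ell$, and has $F''<0$ on $(0,2\ell)$. The metrics $\dd t^2+F^2h$ prove (i). They are invariant under the antipodal map, which settles the case of $\R P^{n+1}$.

For $\mathbb K=\C$ or $\Hq$, view the unit sphere of $\mathbb K^j\oplus\mathbb K$ as the join of the unit spheres of the two summands. Endow it with
\[
\dd t^2+F^2h+r^2h,\qquad t\in[0,\ell],\qquad r(t)=\frac{2\ell}{\pi}\cos\frac{\pi t}{2\ell}.
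\]
This metric is smooth, and all the functions in \eqref{eq:eigen} extend to positive functions on $[0,\ell]$. Hence its quotient $\mathbb KP^j$ by the unit scalars has $\sec>0$. As $\ell\to\infty$, the function $r^{-2}$ tends to zero in $C^2$ on each fixed ball $B_{T+1}$. By \eqref{eq:dual}, the quotient metrics converge there to $\mathfrak p$, which proves (ii).

For (iii), let $V=\R^{n+1}$ be the representation that defines $f$. Over the unit sphere of $\R\oplus V$, glue the trivial bundles with fiber $\Hq$ over $\{t<\frac23\}$ and $\{t>\frac13\}$ by the map \eqref{eq:gauge}, extended independently of $t$. This gives a bundle $E$ as in Subsection~\ref{subsec:setup}. The quotient $SE/S^3$ consists of two disks glued by $f$. Combining the two product connections with a cutoff function of $t$ gives an invariant metric connection that is trivial over $\{t>\frac34\}$. Now apply Proposition~\ref{prop:quotient} to this single connection.
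\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first statement follows from Proposition~\ref{prop:neck} and Lemma~\ref{lem:tips}. For the second, order the twists so that the representations of $f_1,\dots,f_k$ have nonzero fixed vectors. Then $\Sigma_{f_1}\#\cdots\#\Sigma_{f_k}\in\Theta^+_{n+1}$ by Theorem~\ref{thm:path} and Subsection~\ref{subsec:group}. Take $M=\Sigma_{f_0}$.
\end{proof}

\subsection{Totally geodesic hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We saw in Subsection~\ref{subsec:group} that $\Theta^+_{n+1}$ is a subgroup. Each of its elements has a metric with $\sec>0$ and a totally geodesic hypersurface, by Proposition~\ref{prop:neck} and Lemma~\ref{lem:tips}(i).

Conversely, let $(\Sigma,g)$ be a homotopy sphere with $\sec\geq\kappa>0$, and let $Q\subset\Sigma$ be a closed embedded totally geodesic hypersurface, which we may take connected. Since $\Sigma$ is simply connected, $Q$ separates it into two compact domains $W_+$ and $W_-$.

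Let $W$ be one of them, and let $\rho$ be the distance to $Q$ on $W$. As in Cheeger and Gromoll~\cite{cg}, apply the second variation formula to parallel fields along a shortest geodesic to $Q$. At each interior point, this gives a smooth upper barrier for $\rho$ whose Hessian is at most $-\kappa\rho\,(g-\dd\rho^2)$. Consequently,
\[
\Hess e^{-\rho}\geq e^{-\rho}\min\{1,\kappa\rho\}\,g
\]
in the barrier sense. The smoothing procedure of Greene and Wu~\cite{gw} preserves strict convexity on compact sets, and converges in $C^2$ wherever the function is already smooth. Since $\rho$ is smooth near $Q$, we obtain a smooth function $u$ on $W$ that equals $e^{-\rho}$ near $Q$ and has positive-definite Hessian in the interior.

All critical points of $u$ are nondegenerate minima, and $u$ is constant on $Q$ with outward gradient. As $W$ is connected, there is exactly one critical point. The Morse lemma and a gradient-like flow yield a diffeomorphism $\Psi\colon D^{n+1}\to W$ that takes concentric spheres to level sets of $u$. These level sets are convex, so they have $\sec>0$ by the Gauss equation. Setting $\Psi_s(x)=\Psi(sx)$ for $x\in S^n$, we get a path
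\[
s^{-2}\,\Psi_s^*g\in\Pos,\qquad 0<s\leq1.
\]
As $s\to0$, it converges smoothly to the metric of an ellipsoid. This metric lies in $\Pos_0$, because the set of inner products on $\R^{n+1}$ is convex. Hence $\Psi_1^*g\in\Pos_0$.

Applying this to both sides gives diffeomorphisms $\varphi_\pm\colon S^n\to Q$ that extend to diffeomorphisms $D^{n+1}\to W_\pm$ and satisfy $\varphi_\pm^*g\in\Pos_0$. After composing one of them with a reflection, we may assume that $f=\varphi_-^{-1}\circ\varphi_+$ preserves orientation. Then $\Sigma=\pm\Sigma_f$. Since $f^*(\varphi_-^*g)=\varphi_+^*g$, the map $f^*$ preserves $\Pos_0$, and so $\Sigma\in\Theta^+_{n+1}$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Low dimensions}
Recall from Kervaire and Milnor~\cite{km} that $\Theta_7$, $\Theta_8$ and $\Theta_{10}$ are cyclic of orders $28$, $2$ and $6$. We use the following models, all of which are quaternionic twists with $b=1$:
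\begin{itemize}
\item[(i)] a generator of $\Theta_7$ is obtained from the action of $S^3$ by conjugation on $\operatorname{Im}\Hq\oplus\Hq$, see Dur\'an~\cite{duran} and Dur\'an, Mendoza and Rigas~\cite{dmr};
\item[(ii)] the exotic $8$-sphere and an element of order $3$ in $\Theta_{10}$ are obtained from representations that have $\Hq$ with the conjugation action as a summand, see Speran\c ca~\cite{speranca} and also \cite{gg1}.
\end{itemize}
In each case, the real axis of $\Hq$ is fixed.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The first statement follows from Theorem~\ref{thm:path}. By (i), (ii) and Subsection~\ref{subsec:group}, we have $\Theta_7^+=\Theta_7$ and $\Theta_8^+=\Theta_8$. This proves the statement on $S^6$ and $S^7$ for orientation-preserving diffeomorphisms. The general case follows, since composing $f$ with a reflection on the left does not change $f^*h$.

By Hitchin~\cite{hitchin}, the homomorphism $\alpha\colon\Theta_{10}\to\mathbb Z_2$ is onto, and it vanishes on spheres with positive scalar curvature. Thus $\Theta^+_{10}\subset\ker\alpha$ by Theorem~\ref{thm:B}. As $\ker\alpha$ has order $3$, equality holds by (ii).
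\end{proof}

\subsection{Higher dimensions}
For $p\geq5$, every element in the image of the plumbing pairing
\[
\sigma_{p,3}\colon\pi_p\mathrm{SO}(3)\otimes\pi_3\mathrm{SO}(p)\longrightarrow\Theta_{p+4}
\]
is given by a quaternionic twist for the representation $\R^{p-4}\oplus\Hq^2$, see \cite[Thm.~C]{lly}. The first summand is trivial, so Theorem~\ref{thm:path} gives the following.

\begin{corollary}
For all $p\geq5$, the image of $\sigma_{p,3}$ is contained in $\Theta^+_{p+4}$.
\end{corollary}

\begin{example}
The sphere $\Sigma^{15}$ of \cite[Cor.~1.2]{lly} lies in the image of $\sigma_{11,3}$ and bounds no parallelizable manifold. By Theorem~\ref{thm:B}, it admits $\sec>0$ with a totally geodesic hypersurface. By Theorem~\ref{thm:C}, the sum $\Sigma^{15}\#\Sigma_f$ admits $\sec>0$ for every quaternionic twist $f$ of $S^{14}$, whatever its representation.
\end{example}

\section{Some Remarks and Open Questions}\label{sec:open}

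\subsection{Ricci flow}
The paths constructed above cannot be deformed into the space of pinched metrics while fixing their endpoints. This has the following consequence, which applies in particular to $S^6$.

\begin{corollary}
If $n\geq5$ and $\Theta^+_{n+1}\neq0$, then some metric in $\Pos_0$ has a normalized Ricci flow that does not converge to a metric of constant curvature.
\end{corollary}

\begin{proof}
Take a path in $\Pos_0$ from $h$ to $f^*h$, with $\Sigma_f$ exotic, and suppose that the flow converges to constant curvature for every metric on it. By Huisken~\cite{huisken}, there is an open, scale-invariant curvature condition that holds for round metrics, is preserved by the flow, and implies pointwise strict $\frac14$-pinching. By continuous dependence on initial data and compactness, the whole path satisfies it after some finite time. The endpoints are stationary, so the mapping torus of $f$ carries a fiberwise pointwise strictly $\frac14$-pinched metric. By \cite{fgko}, such a sphere bundle is linear. Then $f$ is isotopic to the identity, a contradiction.
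\end{proof}

\subsection{The size of the subgroup}
By Theorem~\ref{thm:B} and \cite{hitchin}, we have $\Theta^+_{n+1}\subset\ker\alpha$ for all $n\geq5$. Equality holds for $n=6,7,9$ by Theorem~\ref{thm:A}.

\begin{problem}
Is $\Theta^+_{n+1}=\ker\alpha$ in every dimension?
\end{problem}

The proof of Theorem~\ref{thm:path} uses a fixed point of the action in an essential way. The fiber radius must stop being concave somewhere, and the resulting error is absorbed near the north pole, where the action fields are short. We do not know how to treat representations without nonzero fixed vectors. More generally, we ask:

\begin{problem}
Does every homotopy sphere of dimension $n+1\geq6$ that admits $\sec>0$ belong to $\Theta^+_{n+1}$?
\end{problem}

An affirmative answer would imply that all such spheres are closed under connected sums.

\end{document}
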